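\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\cX}{{\cal X}}\newcommand{\cY}{{\cal Y}}\newcommand{\cZ}{{\cal Z}}
\newcommand{\cL}{{\cal L}}\newcommand{\cM}{{\cal M}}\newcommand{\cK}{{\cal K}}
\newcommand{\cE}{{\cal E}}\newcommand{\bP}{{\bf P}}
\newcommand{\CM}{{\rm CM}}\newcommand{\MA}{{\rm MA}}\newcommand{\WP}{\omega_{\rm WP}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\title{The sharp lower bound on the CM degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

The theory of holomorphic bundles over a compact Riemann surface $\Sigma$ contains two formulae which equate a curvature integral with the answer to an algebraic extremal problem. The first, due to Atiyah and Bott \cite{AB}, concerns a single bundle. It computes the infimum of the Yang--Mills functional from the Harder--Narasimhan filtration. The second concerns a family. Let $B^\circ$ be the complement of a finite set in a compact curve $B$, and take an algebraic family of stable bundles on $\Sigma$ parametrised by $B^\circ$. Each member has a projectively flat unitary connection, and the $L^2$ norm of the variation of these connections defines an area form on $B^\circ$. With a suitable normalisation,
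$$ {\rm Area}(B^\circ)=\min_{\cE}\ c_2({\rm End}\,\cE), $$
where $\cE$ runs over the extensions of the family to $\Sigma\times B$. One inequality is Chern--Weil theory. The other rests on Langton's theorem \cite{La} that the missing members can be filled in by semistable bundles.

Donaldson \cite{Do} proved one half of the analogue of the first formula for K\"ahler metrics: the Futaki invariants of test configurations bound the Calabi functional from below. He conjectured that this bound is sharp. That has now been proved by Hisamoto \cite{Hi}, building on \cite{Xia,Li,BJ,Tr}. In this paper we prove the analogue of the second formula.

Consider an algebraic family of polarised manifolds over $B^\circ$, each with a constant scalar curvature K\"ahler (cscK) metric. The area form is now the Weil--Petersson form $\WP$ of Fujiki and Schumacher \cite{FS}. The extensions are the {\it models} $\cY$ of the family, over $B$ or a finite cover of it. The characteristic number is the {\it CM degree}, which for a test configuration is the Futaki invariant. We shall show that
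\begin{equation}\label{main}
\int_{B^\circ}\WP=\inf_{\cY}\ \CM(\cY).
\end{equation}
No assumption is made on the automorphism groups, on the polarisation, or on the way the family degenerates. In particular the Weil--Petersson area, defined by solving a fourth order equation on every fibre, is an algebraic invariant of the generic fibre.

The inequality $\leq$ is essentially known \cite{FS,PRS}. For a product family it contains Donaldson's result that cscK manifolds are K-semistable. The problem of minimising the CM degree goes back to Wang and Xu \cite{WX} and Odaka \cite{Od}, and Frey \cite{Fr} has recently extended Donaldson's inequality to this setting. As far as we know, equality in (\ref{main}) was previously available only where there is a preferred limit, playing the part of Langton's, and the metrics can be followed up to it. The main cases are the K\"ahler--Einstein ones; see \cite{SSW,LWX}.

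That route is closed in general. We give a family of cscK surfaces for which both sides of (\ref{main}) are {\it irrational}. So no model attains the infimum. It also follows that moduli spaces of cscK manifolds cannot, in general, be compactified so that the CM bundle extends as a ${\bf Q}$-line bundle with continuous Weil--Petersson potentials. We do not construct a limiting object for a minimising sequence of models, although one expects a non-Archimedean one.

The proof is by finite-dimensional approximation, as in \cite{Do}, but the approximation has to be uniform as the fibre degenerates. We replace the Mabuchi energy by the regularisation of Darvas and Zhang \cite{DZ1}. Following an idea of C.~Li \cite{Li}, we use the entropy of a cscK metric to control its distance from the Fubini--Study metrics of one {\it fixed} degree. The main new step is then to regard the regularised energy as a function of the fibre and the projective embedding together. By the positivity theorem of Schumacher and P\u aun \cite{Sch,Pa} it is a difference of plurisubharmonic functions. A form of the valuative criterion of \cite{BFJ} reduces its estimation to holomorphic arcs, and along an arc the required model is a canonical model in the sense of \cite{BCHM}. This last step is a counterpart for families of the entropy regularisation proved for test configurations by Trusiani \cite{Tr}; see also \cite{DZ2}.

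\section{Models}

We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. A metric on a line bundle is described by its weight $\psi$, and has curvature $dd^c\psi$. A weight $\psi$ on a canonical bundle is the same as a volume form $e^\psi$.

Let $\pi:X^\circ\to B^\circ$ be a smooth projective morphism with connected fibres $X_t$ of dimension $n$, and let $L$ be a relatively ample line bundle. On a fibre, put $V=L^n$ and $\hat S=-nK\cdot L^{n-1}/V$. A {\it model} consists of:
\begin{itemize}
\item a finite map $B'\to B$ from a smooth projective curve;
\item a normal projective variety $\cY$, flat over $B'$, with a relatively ample ${\bf Q}$-line bundle $\cM$;
\item an identification of the generic fibre of $(\cY,\cM)$ with that of the pull-back of $(X^\circ,L)$.
\end{itemize}
Its CM degree is the rational number
$$ \CM(\cY)=\frac{1}{V\deg(B'/B)}\left(K_{\cY/B'}\cdot\cM^n+\frac{\hat S}{n+1}\cM^{n+1}\right). $$
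Normalised base change does not increase $\CM$. If the fibres are reduced then the base change is already normal and $\CM$ is unchanged.

Suppose that $\omega$ is the curvature of a metric on $L$, positive on the fibres. The volume forms $\omega^n$ define a metric on the relative canonical bundle, with curvature $\kappa$ say. Let $\xi$ be the lift of $\partial/\partial t$ orthogonal to the fibres. Regard $\omega,\kappa$ as Hermitian forms and put $b=\omega(\xi,\bar\xi)$. Then on each fibre \cite{Sch,Pa}
\begin{equation}\label{sch}
\kappa(\xi,\bar\xi)={\rm tr}_\omega\, dd^c b+|\bar\partial\xi|^2 .
\end{equation}
Now assume that every $(X_t,L_t)$ has a cscK metric. After deleting finitely many points of $B^\circ$, these metrics can be chosen to vary smoothly, locally in $t$ \cite{FS,RST}. The Weil--Petersson form is
$$ \WP=\frac1V\,\pi_*\left(\kappa\wedge\omega^n+\frac{\hat S}{n+1}\omega^{n+1}\right). $$
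By (\ref{sch}) its density is the mean value of $|\bar\partial\xi|^2$, so $\WP\geq0$. It is independent of the choices, by (\ref{curv}) below.

\begin{thm}
If every fibre $(X_t,L_t)$ admits a cscK metric then the integral of $\WP$ over $B^\circ$ equals the infimum of $\CM(\cY)$ over all models $\cY$.
\end{thm}

The statement is unaffected if we shrink $B^\circ$, replace $L$ by a power, or pass to a finite cover of $B$. So we may assume that a torus $T$, perhaps just the scalars, acts on the family and is a maximal torus of ${\rm Aut}(X_t,L_t)$ for every $t\in B^\circ$. By semistable reduction \cite{KKMS}, which is equivariant for a connected group, we may also assume that there is a $T$-equivariant model $(\cX,\cL)$ over $B$, with $\cX$ smooth, $\cL$ an ample line bundle, and all fibres reduced with simple normal crossings.

``Invariant'' will mean invariant under the compact subgroup of $T$. Fix an invariant metric on $\cL$ whose curvature $\omega_0$ is K\"ahler. Fix an invariant metric $\psi_0$ on $\cK=K_{\cX/B}$, with curvature $\kappa_0$, and write $\Omega=e^{\psi_0}$ for the resulting volume forms on the fibres. Choose an integer $c$ with $-c\omega_0<\kappa_0<c\omega_0$.

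A {\it potential} on $X_t$ is a smooth function $\phi$ with $\omega_\phi=\omega_0+dd^c\phi>0$. Put $\MA(\phi)=\omega_\phi^n/V$ and
$$ E(\phi)=\frac1{(n+1)V}\sum_{i=0}^n\int\phi\,\omega_\phi^i\omega_0^{n-i},\qquad
E_\chi(\phi)=\frac1V\sum_{i=0}^{n-1}\int\phi\,\chi\,\omega_\phi^i\omega_0^{n-1-i}. $$
The Mabuchi energy is $M=H+R$, where
$$ H(\phi)=\int\log\frac{\MA(\phi)}{\Omega}\ \MA(\phi),\qquad R=E_{\kappa_0}+\hat SE. $$
Its minimum $m(t)$ is attained by the cscK metrics \cite{BB}. Differentiating the fibre integrals gives
\begin{equation}\label{curv}
dd^cm=\WP-\frac1V\pi_*\left(\kappa_0\wedge\omega_0^n+\frac{\hat S}{n+1}\omega_0^{n+1}\right).
\end{equation}

Let $p\in B\setminus B^\circ$, let $t$ be a coordinate on a small disc $\Delta$ about $p$, and put $\lambda=\log|t|^{-2}\geq1$. Working in coordinates on $\cX$ with $t=z_0\cdots z_l$, one finds that on $X_t$
\begin{equation}\label{vol}
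C^{-1}\omega_0^n\leq\Omega\leq C|t|^{-2}\omega_0^n,\qquad\int_{X_t}\Omega\leq C\lambda^n .
\end{equation}
So the last term in (\ref{curv}) has density $O(\lambda^n)$, and hence a continuous potential. Also $m\leq M(0)\leq C$. Thus $m$ is the sum of a continuous function and a subharmonic function on the whole disc. Let $\nu_p$ be its Lelong number at $p$. Then the mean of $m/\lambda$ over small circles tends to $-\nu_p$, and
\begin{equation}\label{lel}
m(t)\leq-\nu_p\lambda+C,\qquad\int_{B^\circ}\WP=\CM(\cX)-\sum_p\nu_p .
\end{equation}

A {\it local model} at $p$ is defined like a model, but over a disc with coordinate $s$, where $s^e=t$. It is required to agree with the given family for $s\neq0$. Take a smooth $\cZ$ dominating both $\cY$ and the pull-back of $\cX$, write $K_\cZ$ for its relative canonical bundle, and set
$$ d(\cY)=\frac1{eV}\left((K_\cZ-\cK)\cdot\cM^n+\cK\cdot(\cM^n-\cL^n)+\frac{\hat S}{n+1}(\cM^{n+1}-\cL^{n+1})\right). $$
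This makes sense because $K_\cZ-\cK$ and $\cM-\cL$ are divisors supported in the central fibre. Theorem 1 is a consequence of the following local statement.

\begin{thm}
We have $-\nu_p=\inf d(\cY)$, the infimum being over all local models at $p$, or over those with reduced central fibre.
\end{thm}

Indeed, enlarge the set of punctures so that a given global model agrees with the family elsewhere. Then $\CM(\cY)-\CM(\cX)$ is the sum over $p$ of a weighted average of the numbers $d$ at the points above $p$. With (\ref{lel}) this gives $\CM(\cY)\geq\int\WP$. Conversely, choose a nearly optimal local model with reduced fibre at each $p$. Choose a cover of $B$ whose ramification indices over the punctures are sufficiently divisible. Pull back the local models and glue them into the family. The result carries a relatively ample bundle, so it is projective, and its CM degree is nearly $\CM(\cX)-\sum\nu_p$.

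One half of Theorem 2 is elementary. Let $D$ be a divisor in the central fibre of $\cZ$. A smooth metric on a bundle and a smooth metric on its twist by $D$ differ by a function $f$ with $f+\log|s_D|^2$ smooth. For a smooth closed $(n,n)$-form $\alpha$ on $\cZ$,
\begin{equation}\label{slope}
\int_{X_s}f\alpha=(D\cdot\alpha)\log|s|^{-2}+O(1).
\end{equation}
This follows from the Poincar\'e--Lelong formula, since the push-forward of a smooth volume form has density in $L^{1+\epsilon}$. Let $w_s$ be the potentials of a smooth, fibrewise positive metric on $\cM$. If $\psi$ is a smooth metric on $K_\cZ$ then $\MA(w_s)\leq Ce^{\psi}$, so $H(w_s)\leq\int(\psi-\psi_0)\MA(w_s)+C$. Now (\ref{slope}) gives $m\leq M(w_s)\leq d(\cY)\lambda+C$, and therefore
\begin{equation}\label{easy}
-\nu_p\leq d(\cY).
\end{equation}
The other half occupies Sections 3, 4 and 5. Before starting on it we use Theorem 1 to compute an area.

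\begin{thm}
There is a family of polarised cscK surfaces over a Zariski open set in $\bP^1$ whose Weil--Petersson area is irrational. No model of this family minimises the CM degree.
\end{thm}

Let ${\cal P}$ be the blow-up of $(\bP^1\times\bP^1)\times\bP^1$ along the diagonal in the fibre over $0$. Let $\cE$ be the exceptional divisor and $F$ a fibre, and write $(a_1,a_2)$ for the pull-back of ${\cal O}(a_1,a_2)$. We have $(a_1,a_2)\cdot\cE^2=-a_1-a_2$ and $\cE^3=-2$. The class $(a_1,a_2)-y\cE$ is relatively ample for $0<y<\min a_i$.

Fix $l$ so that $A=(2,2)-\cE+lF$ is ample. For large $q$ let ${\cal W}$ be the double cover of ${\cal P}$ branched along a general member of $|2(qA-K_{{\cal P}/\bP^1})|$. Then ${\cal W}$ is smooth and $K_{{\cal W}/\bP^1}=qA$. The fibre over $0$ has two components, crossing normally. By a count of $2$-jets, the other fibres are irreducible with at worst nodes.

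Polarise by $\cL_y=(3,4)-y\cE$. Then $\hat S=-7q/6$, and on a smooth fibre both $K$ and $-\hat SL-K$ are ample. Hence the Mabuchi energy is proper \cite{SW} and there is a cscK metric \cite{CC}. We compute
$$ \CM({\cal W},\cL_y)=q\left(l+\frac{f(y)}{24}\right),\qquad f(y)=-14y+\frac{37}6y^2-\frac79y^3 . $$
The cubic $f$ has a critical point at $y_0=(37-\sqrt{193})/14\in(0,3)$. Write $\cL$ for the real class $\cL_{y_0}$. The equation $f'(y_0)=0$ and the value of $\hat S$ say that $2A\cL-\frac76\cL^2$ vanishes on every component of every fibre.

Let $(\cY,\cM)$ be any model, let $\cZ$ be a common resolution, and put $D=\cM-\cL$. Then $\CM(\cY)-\CM({\cal W},\cL)$ is a positive multiple of
$$ (K_\cZ-qA)\cdot\cM^2+qD\cdot\left(2A\cL-\tfrac76\cL^2\right)-qD^2\cdot\left(\tfrac7{18}\cM+\tfrac79\cL-A\right). $$
The first term is non-negative, because every base change of ${\cal W}$ has canonical singularities, of the forms $z_1z_2=s^e$ and $z_1z_2+z_3^2=s^e$. The second term is zero. Modulo $F$ we have
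$$ \tfrac79\cL-A=\left(\tfrac13,\tfrac{10}9\right)-\tfrac{19-\sqrt{193}}{18}\,\cE , $$
which is relatively ample. As $D$ is supported in fibres, the Hodge index theorem shows that the third term, with its sign, is non-negative.

Letting rational $y$ tend to $y_0$, we see that $\inf\CM=q(l+f(y_0)/24)$, and by Theorem 1 this is the area. The two critical values of $f$ are distinct and Galois conjugate, so $f(y_0)$ is irrational. This proves Theorem 3.

\section{Differential geometric estimates}

From now on we work over the disc $\Delta$. Constants $C$ do not depend on $t$, on the potentials, or on the parameters $\beta,k$ introduced below. Constants $C_k$ may depend on $\beta$ and $k$.

The functional $E$ is increasing and concave, with derivative $\MA$. Put
$$ j(\phi,u)=E(\phi)-E(u)+\int(u-\phi)\MA(\phi),\qquad I(\phi,u)=j(\phi,u)+j(u,\phi), $$
and $J(\phi)=j(0,\phi)$. Recall that $I/(n+1)\leq j\leq I$, and that $J$ is convex. Writing $I$ as a sum of mixed Dirichlet integrals gives
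\begin{equation}\label{scale}
I(\phi,\theta\phi)\leq C(1-\theta)^2J(\phi)\qquad(0\leq\theta\leq1).
\end{equation}
Let $\|df\|_\chi^2=V^{-1}\int df\wedge d^cf\wedge\om_\chi^{n-1}$, where $\om_\chi=\omega_0+dd^c\chi$. We use two estimates from \cite[Theorem 1.8, Lemma 1.9]{BBEGZ}, whose constants depend only on $n$. With $\alpha=2^{1-n}$ they read
\begin{equation}\label{tri}
I(u,w)\leq C\big(I(u,\chi)+I(\chi,w)\big),
\end{equation}
\begin{equation}\label{hol}
\|d(u-w)\|^2_\chi\leq CI(u,w)^\alpha\big(I(u,\chi)+I(w,\chi)\big)^{1-\alpha}.
\end{equation}

\begin{lem}
For any smooth function $f$ on $X_t$, using the metric $\omega_0$,
$$ \inf_{a\in{\bf R}}\|f-a\|_{L^1}\leq C\lambda^{1/2}\|df\|_{L^2}. $$
\end{lem}

The $X_t$ are minimal in $\cX$, so they have bounded mean curvature in an isometric Euclidean embedding of $\cX$. The Michael--Simon inequality \cite{MS} therefore gives $\|f\|_{L^{2n/(2n-1)}}\leq C(\|df\|_{L^1}+\|f\|_{L^1})$.

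In each component of $X_0$ take a large connected compact domain avoiding the singular set of $X_0$, and transport it to a domain $W_i\subset X_t$. The complement of the $W_i$ has uniformly small volume. By H\"older's inequality its contribution can be absorbed, so
$$ \|f-a\|_{L^1}\leq C\Big(\|df\|_{L^1}+\sum_i\|f-a\|_{L^1(W_i)}\Big). $$
Each $W_i$ satisfies a uniform Poincar\'e inequality, so it remains to compare the means of $f$ on the different $W_i$. If two components meet, the corresponding domains are joined by a neck $\{z_0z_1=t\}\times({\rm ball})$. The annulus here has modulus $O(\lambda)$, so the means of $f$ on its two ends differ by at most $C\lambda^{1/2}\|df\|_{L^2}$. Since $X_0$ is connected, the Lemma follows.

\begin{lem}
For each $\eta>0$ there is a constant $C_\eta$, independent of $t$, such that all potentials $u,w$ satisfy
$$ |R(u)-R(w)|\leq\eta\,(J(u)+\lambda)+C_\eta I(u,w). $$
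\end{lem}

Put $f=u-w$ and $\chi=(u+w)/3$, so that $\omega_0+\omega_u+\omega_w=3\omega_\chi$. At a point $\phi$ of the segment from $w$ to $u$, the derivative of $R$ along the segment is $V^{-1}$ times
$$ \int f\,(n\kappa_0\omega_\phi^{n-1}+\hat S\omega_\phi^n)=\int f\,(n\kappa_0\omega_0^{n-1}+\hat S\omega_0^n)+\int f\,dd^c\phi\wedge\Theta . $$
Here $\Theta$ is a difference of closed positive forms, each bounded by $C\omega_\chi^{n-1}$. The first integral on the right pairs $f$ with a bounded density of total integral zero. By Lemma 1 it is at most $C\lambda^{1/2}\|df\|_\chi$ in modulus. After integration by parts the second is at most $C\|d\phi\|_\chi\|df\|_\chi$.

Put $Y=\lambda+J(u)+I(u,w)$. By (\ref{tri}) and convexity, $J(w)$, $J(\phi)$ and $J(\chi)$ are at most $CY$. Then (\ref{tri}) and (\ref{hol}) give $\|d\phi\|_\chi^2\leq CY$ and $\|df\|_\chi^2\leq CI(u,w)^\alpha Y^{1-\alpha}$. So $|R(u)-R(w)|\leq CI(u,w)^{\alpha/2}Y^{1-\alpha/2}$, and we finish by Young's inequality.

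\medskip

Let $\beta>c$ be an integer. By the theorem of Aubin and Yau, for each potential $u$ there is a unique potential $v$ with
\begin{equation}\label{AY}
\MA(v)=e^{\beta(v-u)}\Omega .
\end{equation}
Following \cite{DZ1}, define $G(u)=\beta(E(v)-E(u))+R(u)$. It does not change when a constant is added to $u$.

\begin{lem}
For all potentials $u,\phi$,
\begin{equation}\label{Gup}
G(u)\leq H(\phi)+\beta j(\phi,u)+R(u).
\end{equation}
Given $\eta>0$, if $\beta$ is large enough then for all potentials $u,w$,
\begin{equation}\label{Glow}
G(u)+\eta(J(u)+\lambda)\geq\beta\!\int(w-u)\MA(w)+R(w)+I(u,w)-\log\!\int e^{\beta(w-u)}\Omega .
\end{equation}
When $w=v$ the right hand side of (\ref{Glow}) is $M(v)+I(u,v)$.
\end{lem}

Jensen's inequality for the measure $\MA(\phi)$ gives
\begin{align*}
\beta E(w)-\log\int e^{\beta(w-u)}\Omega&\leq H(\phi)+\beta E(w)-\beta\int(w-u)\MA(\phi)\\
&\leq H(\phi)+\beta E(u)+\beta j(\phi,u),
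\end{align*}
the second step by concavity of $E$. For $w=v$ the left hand side is $\beta E(v)$, which proves (\ref{Gup}). For $\phi=v$ the right hand side is $\beta E(v)$, by (\ref{AY}). Hence
$$ G(u)\geq\beta(E(w)-E(u))+R(u)-\log\int e^{\beta(w-u)}\Omega . $$
Now $E(w)-E(u)=\int(w-u)\MA(w)+j(w,u)$, so (\ref{Glow}) follows from Lemma 2 once $\beta\geq(n+1)(C_\eta+1)$. The last statement is immediate from (\ref{AY}).

\medskip

We measure the size of a potential by $N(\phi)=\sup\phi-E(\phi)\geq J(\phi)$. The torus $T$ acts on metrics on $L$, and so on invariant potentials. This action preserves $I$, and $E(\tau\cdot\phi)=E(\phi)+\langle\ell,\log|\tau|^2\rangle$. The vector $\ell$ is given by the leading term of the total weight on $H^0(X_t,L^k)$ \cite[Proposition 3]{Do}, so it is independent of $t$. Set
$$ N_T(\phi)=\inf_{\tau\in T}N(\tau\cdot\phi),\qquad J_T(\phi)=\inf_{\tau\in T}J(\tau\cdot\phi). $$
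Note that $N_T+E$ is an increasing functional which commutes with the addition of constants. On each $X_t$ choose an invariant cscK potential $\phi_t$. Moving it by $T$, we arrange that
$$ \sup\phi_t=0,\qquad N(\phi_t)\leq N_T(\phi_t)+1 . $$
Put $\Lambda=\Lambda(t)=\lambda+N(\phi_t)=\lambda-E(\phi_t)$. Since $M(\phi_t)\leq M(0)\leq C$, Lemma 2 gives
\begin{equation}\label{ent}
H(\phi_t)\leq C\Lambda .
\end{equation}

For large $k$, choose a frame $\sigma=(\sigma_i)$ of $\pi_*\cL^k$ over $\Delta$ made of weight vectors for $T$. It restricts to a basis of sections on every fibre, and defines an embedding of every fibre. Since $X_0$ is reduced, a section $\sum a_i\sigma_i$ has supremum on $X_t$ comparable to $|a|$, and its $L^2(\Omega)$ norm is at least $C_k^{-1}|a|$.

Let $P$ be the projective space of matrices commuting with $T$, with its standard volume form, and let $P^\circ\subset P$ be the invertible ones. For an invertible matrix $g$ put
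$$ f_g=\frac1k\log\sum_i|(g\sigma)_i|^2,\qquad u_g=\theta f_g,\qquad\theta=1-\frac c\beta . $$
The quantities $G(u_g)$, $N(f_g)$ and $N_T(f_g)$ are functions on $\Delta^*\times P^\circ$.

\begin{prop}
Let $\eta>0$. If $\beta$ is large, and then $k$ is large, there is a constant $A$ with the following property. For all small $t$ there is a set $U_t\subset P^\circ$, of measure at least $e^{-A\Lambda}$, on which
$$ G(u_g)\leq m(t)+\eta\Lambda,\qquad N(f_g)\leq2\Lambda,\qquad N_T(f_g)\geq N_T(\phi_t)-\eta\Lambda . $$
\end{prop}

Write $\phi=\phi_t$ and $k'=k-c'$, where $c'$ is a constant to be fixed in a moment. Choose $g_0$, commuting with $T$, so that $g_0\sigma$ is orthonormal for the norm $\int|s|^2e^{-k'\phi}\Omega$. As $\phi\leq0$ we have $\|g_0\|\leq C_k$. We claim that, for small $t$, the potential $f=f_{g_0}$ satisfies
\begin{equation}\label{berg}
f\geq\frac{k'}k\phi-\frac{C\Lambda}k,\qquad\int\Big(f-\frac{k'}k\phi\Big)\MA(\phi)\leq\frac{C\Lambda}k .
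\end{equation}
The second inequality follows from Jensen's inequality and (\ref{ent}), because $\int e^{kf-k'\phi}\Omega=\dim H^0(X_t,L^k)$.

The first is Demailly's construction \cite{Dem}, with attention to the constants. Since $|d\pi|\geq C^{-1}|t|$ along $X_t$, each $x\in X_t$ is the centre of a coordinate ball of radius $C^{-1}|t|$ in which $\omega_0$ is uniformly Euclidean. The Ohsawa--Takegoshi theorem gives a section over this ball with squared norm $e^{k'\phi(x)}$ at $x$, and with weighted $L^2$ norm squared at most $C_k|t|^{-2}$. Choose a function $\rho_x\leq0$ on $\cX$ which differs from $\log{\rm dist}(x,\cdot)^2$ by a uniformly bounded amount and has $dd^c\rho_x\geq-C\omega_0$. Fix $c'$ so that $c'\omega_0+n\,dd^c\rho_x-\kappa_0\geq\omega_0$ for all $x$. Cut off the local section, and correct it by H\"ormander's theorem with the weight $k'\phi+n\rho_x$. This produces a global section with the same value at $x$ and norm squared at most $C_k|t|^{-C}$, the exponent being independent of $k$. So $kf(x)\geq k'\phi(x)-C\lambda-C_k$, which proves the claim.

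We also need the crude bound
\begin{equation}\label{crude}
\inf f\geq-C_k\Lambda .
\end{equation}
Suppose that $f(x)=-a/k$ with $a>0$. Take unitary coordinates $(z_0,z')$ for the embedding given by $\sigma$, such that $x=[1:0]$. Since $\|g_0\|\leq C_k$ we have $f\leq f^a+C_k$, where $f^a$ is the Fubini--Study potential of the embedding $(e^{-a/2}z_0,z')$. The derivative of $E(f^a)$ in $a$ is a fixed negative multiple of the integral of $|z_0|^2/|z|^2$ over the image of this embedding. The image passes through $[1:0]$. By Lelong's lower bound for the volume of an analytic set in a ball, the integral is bounded away from zero. So $E(f)\leq-a/C_k+C_k$. On the other hand $E(f)\geq-C\Lambda$ by (\ref{berg}), and (\ref{crude}) follows.

By (\ref{crude}) we have $|f_g-f|\leq1$ whenever $\|g-g_0\|\leq e^{-C_k\Lambda}$. Let $U_t$ be the image in $P^\circ$ of the invertible matrices in this ball. Its measure is at least $e^{-A\Lambda}$, because $\|g_0\|\leq C_k$. For small $t$, the inequalities (\ref{berg}) hold for all these $f_g$. Put $\theta'=\theta k'/k$ and take $k\geq\beta^2$. Then (\ref{berg}) and (\ref{scale}) give
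$$ j(\phi,u_g)\leq j(\phi,\theta'\phi)+C\Lambda/k\leq C\Lambda/\beta^2 . $$
By (\ref{Gup}) and Lemma 2,
$$ G(u_g)\leq M(\phi)+\frac{C\Lambda}\beta+\frac\eta2\Lambda+\frac{CC_{\eta/2}\Lambda}{\beta^2}, $$
which is the first assertion, for large $\beta$.

Next, $f_g\geq\phi-C\Lambda/k$ and $\sup f_g\leq C_k$, so $N(f_g)\leq2\Lambda$. The same lower bound gives $(N_T+E)(f_g)\geq(N_T+E)(\phi)-C\Lambda/k$. Finally, by (\ref{berg}) and the inequality $\int|\phi|\MA(\phi)\leq(n+1)|E(\phi)|$,
$$ E(f_g)\leq E(\phi)+\int(f_g-\phi)\MA(\phi)\leq E(\phi)+C\Lambda/k . $$
This gives the third assertion and completes the proof.

\section{The finite-dimensional argument}

Fix $\beta$ and $k$. All our data are defined over a slightly larger disc than $\Delta$. Call a function on $\Delta^*\times P^\circ$ {\it admissible} if, up to a bounded function, it is the difference of two quasi-plurisubharmonic functions on $\Delta\times P$. The admissible functions form a vector space containing $\lambda$.

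\begin{lem}
The functions $G(u_g)$, $N(f_g)$ and $N_T(f_g)$ are admissible.
\end{lem}

Let $t$ and the matrix $g$ vary together, and regard $\omega_{f_g}$, $\omega_{u_g}$ and $\omega_v$ as forms on the total space of the resulting family. Here $v$ solves (\ref{AY}) for $u=u_g$; it depends smoothly on the parameters. We have $\omega_{f_g}\geq0$, so $\beta\omega_{u_g}-\kappa_0\geq c\omega_0-\kappa_0\geq0$. By (\ref{AY}),
$$ \beta\omega_v=\kappa+(\beta\omega_{u_g}-\kappa_0), $$
where $\kappa$ is the curvature of the fibre volume forms of $\omega_v$. Restrict to a disc in the parameter space and apply (\ref{sch}) to $\omega_v$. We get $\beta b\geq{\rm tr}\,dd^cb$ on each fibre, so $b\geq0$ by the maximum principle. Thus $\omega_v\geq0$. This is the argument of \cite{Sch,Pa}.

Let $Q$ be one of the functions $E(f_g)$, $E(u_g)$, $E(v)$, $E_{c\omega_0}(u_g)$, $E_{c\omega_0+\kappa_0}(u_g)$. Then $dd^cQ$ is the fibre integral of a positive form, minus a term bounded by $C\pi_*\omega_0^{n+1}$. By (\ref{vol}) this last form has a continuous potential on $\Delta$. Also $Q$ is bounded above when $\|g\|\leq1$; for $E(v)$ this is (\ref{Gup}) with $\phi=0$. So, after adding a continuous function of $t$, the function $Q$ extends plurisubharmonically across $\{t\det g=0\}$. Rescaling $g$ by $\zeta$ changes $Q$ by a multiple of $\log|\zeta|^2$. Subtracting that multiple of $\log\|g\|^2$ gives a quasi-plurisubharmonic function on $\Delta\times P$.

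This deals with $G(u_g)$. It also deals with $N(f_g)$, since $\sup f_g=k^{-1}\log\|g\|^2+O(1)$. Lastly, let $g_\mu$ be the block of $g$ belonging to the weight $\mu$. Up to a bounded error, $k(N_T+E)(f_g)$ is
$$ \inf_x\max_\mu\big(\log\|g_\mu\|^2+\langle\mu-k\ell,x\rangle\big)=\max_{(a_\mu)}\sum_\mu a_\mu\log\|g_\mu\|^2 . $$
The equality is linear programming duality, with $(a_\mu)$ running over the vertices of the polytope of probability vectors such that $\sum a_\mu\mu=k\ell$. The right hand side is plurisubharmonic, and the Lemma follows.

\medskip

By an {\it arc} we mean a holomorphic map $s\mapsto(s^e,g(s))$ from a small disc, with $e\geq1$ and $g(s)\in P^\circ$ for $s\neq0$.

\begin{prop}
Let $F$ be admissible. Suppose that the set of $t$ for which $F(t,\cdot)$ is bounded below on $P^\circ$ is not of measure zero. Then for each $r>0$ there is an integer $a\geq0$ such that $|t|^{2a}e^{-rF}$ is integrable near $\{0\}\times P$. If also $F\geq-o(\lambda)$ along every arc, then we can take $a=0$.
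\end{prop}

Write $F=F_1-F_2$ with $F_1,F_2$ quasi-plurisubharmonic, discarding the bounded term. Let ${\cal I}$ be the multiplier ideal sheaf of germs $h$ for which $|h|^2e^{-rF_1}$ is integrable. It is coherent, so we can take a log resolution on which it becomes ${\cal O}(-\sum a_iD_i)$. Only finitely many $D_i$ meet the preimage of $\{0\}\times P$, and we consider only these. Let $\nu_i$ denote the generic Lelong number of a pulled-back function along $D_i$. If the $h_j$ are local generators of ${\cal I}$, then $rF_1\leq\log\sum|h_j|^2+O(1)$ by the Ohsawa--Takegoshi theorem \cite{Dem}. Hence $a_i\leq r\nu_i(F_1)$.

The numbers $\nu_i(F_1),\nu_i(F_2)$ are the Lelong numbers of the restrictions to almost every member of a family of small discs transverse to $D_i$. If $F\geq-o(\log|s|^{-1})$ on such a disc, then averaging over circles shows that $\nu_i(F_1)\leq\nu_i(F_2)$.

Since $P$ is compact, each $D_i$ either maps onto $\Delta$ or lies over $0$. In the first case we can take the transverse discs inside the fibres of $t$, and for almost every $t$ there is one computing both Lelong numbers. By hypothesis $F$ is bounded below on one of these, so $a_i\leq r\nu_i(F_2)$. In the second case $t$ vanishes on $D_i$, so $a_i\leq r\nu_i(F_2)+a\,{\rm ord}_{D_i}t$ for large $a$. In this case the transverse discs are arcs, after reparametrisation, so under the additional hypothesis the inequality holds with $a=0$.

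By Siu's decomposition theorem these inequalities imply that $|t|^{2a}e^{rF_2}\leq{\rm const}\cdot\sum|h_j|^2$ locally. Thus $|t|^{2a}e^{-rF}$ is bounded by a multiple of the integrable function $\sum|h_j|^2e^{-rF_1}$. This proves the Proposition.

\medskip

We use it through the following observation. If $\int_Pe^{-rF(t,\cdot)}\leq|t|^{-2a-2}$, and $U_t$ has measure at least $e^{-A\Lambda}$, then
\begin{equation}\label{obs}
\sup_{U_t}F(t,\cdot)\geq-\frac{A\Lambda+(a+1)\lambda}r .
\end{equation}
The first application bounds the size of the cscK potentials.

\begin{prop}
There are a constant $C_0$ and a function $Q_0(t)\geq0$, integrable near $0$, such that $\Lambda(t)\leq C_0\lambda$ for all small $t$ with $Q_0(t)\leq|t|^{-2}$.
\end{prop}

The existence of a cscK metric on $X_t$ implies that $M\geq\delta J_T-c_t$ on invariant potentials, for some $\delta>0$ and $c_t$; see \cite{BDL} and \cite[Theorem 1.1]{AJL}. By countability, a single $\delta\in(0,1)$ works for a set of $t$ which is not of measure zero. Take such a $t$, and let $c_t$ stand for any constant depending on it.

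Write $f=f_g$ and $u=u_g$, and let $v$ solve (\ref{AY}). It is invariant, by uniqueness. From (\ref{tri}), (\ref{scale}) and the $T$-invariance of $I$,
$$ J_T(f)\leq C\big(J_T(v)+I(u,v)+\beta^{-2}J(f)\big). $$
On a fixed fibre $N_T\leq J_T+c_t$, and always $J(u)\leq J(f)\leq N(f)$. So (\ref{Glow}), with $w=v$, gives
$$ G(u)+\eta N(f)\geq M(v)+I(u,v)-c_t\geq\delta'N_T(f)-\beta^{-2}N(f)-c_t . $$
Here $\delta'=\delta/C\leq1$ is independent of $\eta,\beta,k$. Put $\eta=\delta'/14$, and fix $\beta,k$ so large that $\beta^{-2}\leq\eta$ and that Lemma 3 and Proposition 1 apply. Then
$$ F=G(u_g)+2\eta N(f_g)-\delta'N_T(f_g) $$
satisfies the first hypothesis of Proposition 2. Take $r\geq\max(1,A/\eta)$, let $a$ be the resulting integer, and put $Q_0(t)=|t|^{2a}\int_Pe^{-rF}$.

On $U_t$ we have $F\leq m(t)+6\eta\Lambda-\delta'(N(\phi_t)-1)$. If $Q_0(t)\leq|t|^{-2}$ we can compare this with (\ref{obs}). Since $m(t)\leq C$, we obtain
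$$ \delta'N(\phi_t)\leq7\eta\,(N(\phi_t)+\lambda)+(a+1)\lambda+C . $$
As $7\eta=\delta'/2$, the result follows.

\section{Algebro-geometric asymptotics}

It remains to understand $G$ along arcs.

\begin{prop}
Let $\eta>0$ and let $\beta$ be large enough for (\ref{Glow}) to hold. For every arc there is a local model $\cY^c$, with reduced central fibre, such that along the arc
$$ G(u_g)+\eta(N(f_g)+\lambda)\geq d(\cY^c)\lambda-o(\lambda). $$
\end{prop}

We first show how this finishes the proof of Theorem 2. Let $d_*$ be the infimum of $d$ over local models with reduced central fibre. It is finite, by (\ref{easy}). Given $\eta>0$, fix $\beta$ and $k$ as in Lemma 3 and Proposition 1, and consider the admissible function
$$ F=G(u_g)+\eta(N(f_g)+\lambda)-d_*\lambda . $$
By (\ref{Glow}) with $w=v$ we have $F\geq m(t)-d_*\lambda$, so $F$ is bounded below for each fixed $t$. By Proposition 4, $F\geq-o(\lambda)$ along every arc. Take $r\geq(A+1)/\eta$. Proposition 2 shows that $Q(t)=\int_Pe^{-rF}$ is integrable near $0$.

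The function $|t|^{-2}$ is not integrable near $0$. So there is a sequence of values $t\to0$ at which $Q_0(t)+Q(t)\leq|t|^{-2}$. For these, (\ref{obs}) and Proposition 1 give
$$ -\eta\Lambda\leq\sup_{U_t}F\leq m(t)+4\eta\Lambda-d_*\lambda . $$
By Proposition 3 it follows that $m(t)\geq(d_*-5C_0\eta)\lambda$ along the sequence. Comparing with (\ref{lel}) we get $-\nu_p\geq d_*-5C_0\eta$. The constant $C_0$ was fixed before $\eta$ was chosen, so $-\nu_p\geq d_*$. Together with (\ref{easy}) this proves Theorem 2, and hence Theorem 1.

\subsection{Proof of Proposition 4}

Lift the arc to a holomorphic matrix $g(s)$. On the pull-back of $\cX$, the sections $g(s)\sigma$ generate $\cL^k$ twisted by an ideal ${\cal J}$. This ideal contains a power of $s$, so it is algebraic over a Zariski neighbourhood of a point in a cover of $B$. The constructions below take place over such a neighbourhood.

After replacing $s$ by a root, semistable reduction gives a smooth $\cY$ which dominates the blow-up of ${\cal J}$, is unchanged for $s\neq0$, and has a reduced simple normal crossing central fibre. Write ${\cal J}{\cal O}_\cY={\cal O}(-D)$. Then $f_{g(s)}$ is the potential of a smooth metric on the relatively semiample bundle $\cL_f=\cL-D/k$. Likewise $u=u_{g(s)}$ is the potential of a smooth metric on $\cL_u=\theta\cL_f+(1-\theta)\cL$. The bundle
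$$ {\cal N}=\beta\cL_u-\cK=(\beta-c)\cL_f+(c\cL-\cK) $$
is relatively semiample. So we can represent it, over the base, by an effective ${\bf Q}$-divisor which makes a klt pair with $\cY$.

Let $K_\cY$ be the relative canonical bundle. For $s\neq0$ the bundle $K_\cY+{\cal N}$ restricts to the ample bundle $\beta L$. By \cite[Theorem 1.2]{BCHM} the pair has a relative canonical model $\cY^c$. This is normal, it agrees with $\cY$ for $s\neq0$, and $\cY\dashrightarrow\cY^c$ is a birational contraction. In particular its central fibre is reduced. It carries a relatively ample ${\bf Q}$-line bundle $\cM$ extending $L$, such that on a common resolution $\cZ$
$$ K_\cY+{\cal N}=\beta\cM+\Gamma, $$
where $\Gamma$ is effective, supported in the central fibre, and exceptional over $\cY^c$. Equivalently,
\begin{equation}\label{can}
\beta(\cM-\cL_u)=K_\cY-\cK-\Gamma .
\end{equation}

Let $w=w_s$ be the potentials of a smooth, fibrewise positive metric on $\cM$, and apply (\ref{Glow}) to $u$ and $w$. By (\ref{can}), $\beta(w-u)+\psi_0$ is a smooth metric on $K_\cY-\Gamma$. As $\Gamma$ is effective, it is bounded above by a smooth metric on $K_\cY$. The central fibre of $\cY$ is reduced with normal crossings, so as in (\ref{vol}) we have
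$$ \log\int_{X_s}e^{\beta(w-u)}\Omega\leq n\log\lambda+O(1). $$

The divisors $\Gamma$ and $K_\cZ-K_\cY$ are exceptional over $\cY^c$, so they have zero intersection with $\cM^n$. Hence (\ref{slope}) and (\ref{can}) give
$$ \beta\int(w-u)\MA(w)=\frac{(K_\cZ-\cK)\cdot\cM^n}V\,\log|s|^{-2}+O(1). $$
Applying (\ref{slope}) to each term of $E_{\kappa_0}$ and $E$ gives
$$ R(w)=\frac1V\left(\cK\cdot(\cM^n-\cL^n)+\frac{\hat S}{n+1}(\cM^{n+1}-\cL^{n+1})\right)\log|s|^{-2}+O(1). $$
Since $\lambda=e\log|s|^{-2}$, the sum of these two expressions is $d(\cY^c)\lambda+O(1)$. Finally $I(u,w)\geq0$ and $J(u)\leq N(f_g)$, so the Proposition follows from (\ref{Glow}).

\end{document}
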